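\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Vortex percolation from spin disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B20, 60K35, 82B43}

\begin{abstract}
We consider the vortex lines of two-component spin models on $\IZ^3$. For the Villain model we prove that they form an infinite cluster at every temperature above the critical one, defined by the divergence of the susceptibility. This is the high-temperature half of the picture of the superfluid transition proposed by Onsager and Feynman. For the XY model we obtain the same conclusion after adding an independent percolation of arbitrarily small density.

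The proof samples the signs of the two spin components by coin flips, and detects the effect of the flips through the winding of the vortex loops. Along the way we show that both models are exponentially weakly mixing, for arbitrary boundary conditions, in the same range of temperatures.
\end{abstract}

\maketitle

\section{Introduction}

Quantized vortex lines entered statistical mechanics with the work of Onsager \cite{Ons} and Feynman \cite{Fey}. They suggested that liquid helium stops being superfluid when its vortex rings, which are small and sparse at low temperature, grow into a tangle that spans the sample. The standard lattice versions of this problem are the XY model and the Villain model \cite{Vil} on $\IZ^3$. Each vertex carries an angle, and the plaquettes around which the angle winds are pierced by closed lines of the dual lattice. In the Villain model these lines decouple exactly from the spin waves and form a loop gas with Biot--Savart interaction.

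At very low temperature the gas is dilute, a fact which underlies the proof of long-range order by Fr\"ohlich and Spencer \cite{FS}. At very high temperature, comparison with independent percolation gives an infinite vortex cluster. The question is whether disorder of the spins by itself forces such a cluster, however close the temperature is to the critical one. Simulations of lattice $O(2)$ models \cite{KLNRR,BKJ} find a percolation threshold very near the critical point, whose exact position depends on the treatment of lines that meet. This leaves little room for crude comparisons, and we know of no earlier proof outside the perturbative regime.

The closest rigorous results concern other line defects. Sheffield and Yadin \cite{SY} studied the vortex lines of an independent three-colouring of space and found a phase in which there are long lines at every scale. Hansen, Kj\ae r and Klausen \cite{HKK} (see also \cite{HK}) proved a polynomial lower bound on connection probabilities for the loop $O(1)$ model, which describes the vortices of $\IZ_2$ gauge theory, throughout the confined phase. Neither of these bounds produces an infinite cluster.

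Our starting point is the work of van de Brug, Camia and Lis \cite{BCL} on planar loop soups. They encode a family of loops by its total winding around a point. They then analyze the parity of this winding by conditioning on the amplitude of a free field, which leaves an Ising model that is sampled by tossing one coin per cluster. (Cluster representations of signs go back to \cite{Wol,Cha,Lup}; see \cite{DF} for the Villain model.) We use the same pair of ideas for a two-component field, with winding around a point replaced by linking with a curve. Reversing the coins in a half-space rotates the spins there by $\pi$, and linking numbers show that this is incompatible with all vortex clusters being small.

In Section~\ref{sec:vortex} we define the vortices and state the main result: in the Villain model they percolate for all $\beta<\beta_c$. We reduce it to a statement about sprinkled vortices that holds for both models. Section~\ref{sec:mixing} introduces the coin flips and uses them to prove weak mixing. The linking argument is in Section~\ref{sec:linking}. Vortices are not known to satisfy any correlation inequality, so the passage from long clusters to infinite ones needs further work. In Section~\ref{sec:sampling} we write the spins as a function of independent variables, and in the final section we use this representation to run a sharp threshold argument.

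\section{Vortex lines and the Villain model}\label{sec:vortex}

Fix $\beta>0$. The edge weights of the \emph{XY model} and of the \emph{Villain model} are, respectively,
\[
w(t)=e^{\beta\cos t}\qquad\text{and}\qquad w(t)=\sum_{n\in\IZ}e^{-\beta(t+2\pi n)^2/2}.
\]
Let $\Lambda\subset\IZ^3$ be finite, $E$ a set of edges, and $\xi:\IZ^3\to\IR/2\pi\IZ$. We write $\mu^\xi_{\Lambda,E}$ for the law of angles $\theta$ that equal $\xi$ outside $\Lambda$ and have density proportional to $\prod w(\theta_y-\theta_x)$, the product being over the edges $xy\in E$ that touch $\Lambda$. Let $\Lambda_n(x)$ be the $\ell^\infty$ ball of radius $n$ around $x$, in $\IZ^3$ or in its dual, and let $\Lambda_n=\Lambda_n(0)$. Diameters are taken in $\ell^\infty$, and $|x|$ is the Euclidean norm. With $\langle\cdot\rangle_{\Lambda_n}$ denoting free boundary conditions, set
\[
\beta_c=\sup\Big\{\beta:\ \sup_n\sum_{x\in\Lambda_n}\langle\cos(\theta_0-\theta_x)\rangle_{\Lambda_n}<\infty\Big\}.
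\]
We assume throughout that $\beta<\beta_c$. By Theorem~\ref{thm:mixing} below there is then a unique Gibbs measure $\mu$. Constants $C,c>0$ may depend on $\beta$ and change from line to line.

A \emph{lift} of $\theta$ is an antisymmetric real function $\omega$ on oriented edges with $\omega_{xy}\in\theta_y-\theta_x+2\pi\IZ$. Its \emph{vorticity} $d\omega/2\pi$ assigns to a plaquette the circulation of $\omega$ around it, divided by $2\pi$. This is a divergence-free integer flow on the dual lattice. The \emph{vortex set} $\cV(\omega)$ is the set of dual edges on which the flow is not zero, and its connected components are the \emph{vortex clusters}. The Villain model comes with its own lift: given $\theta$, the $\omega_e$ are independent, with probabilities proportional to $e^{-\beta\omega_e^2/2}$.

\begin{theorem}[Vortex percolation]\label{thm:main}
In the Villain model on $\IZ^3$ with $\beta<\beta_c$, there is almost surely an infinite vortex cluster.
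\end{theorem}

Let $(U_v)_{v\in\IZ^3}$ be independent uniform labels. We call a lift \emph{local} if
\begin{itemize}
\item each $\omega_e$ is a measurable function of the labels and the differences $\theta_y-\theta_x$ within a bounded distance of $e$, by a rule that commutes with translations in $2\IZ^3$;
\item the law of $\cV(\omega)$ under $\mu$ is invariant under sign changes and cyclic permutations of the coordinates.
\end{itemize}
The Villain lift is local, and so is the usual choice $\omega_e\in(-\pi,\pi)$ for the XY model.

\begin{theorem}[Sprinkled vortices]\label{thm:sprinkled}
Consider the XY or the Villain model on $\IZ^3$ with $\beta<\beta_c$, and any local lift $\omega$. For every $s>0$, the union of $\cV(\omega)$ with an independent Bernoulli bond percolation of parameter $s$ almost surely has an infinite cluster.
\end{theorem}

The proof is completed in Section~\ref{sec:infinite}. It implies Theorem~\ref{thm:main} because the Villain model contains its own sprinkling.

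\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cE$ consist of the edges in direction $i$ whose coordinate $x_{i+1}$ is even and whose coordinate $x_{i+2}$ is odd, for $i=1,2,3$ (indices modulo $3$). Every plaquette contains exactly one edge of $\cE$. Moreover, $\cE$ is invariant under $2\IZ^3$, sign changes and cyclic permutations.

Condition on $\theta$ and on the Villain lift $\omega$ outside $\cE$. For $e\in\cE$, the vorticities of the four plaquettes containing $e$ now depend only on $\omega_e$. Let $N_e$ be the set of values of $\omega_e$ for which at least one of them vanishes, so that $1\le|N_e|\le4$. Call $e$ \emph{full} if $\omega_e\notin N_e$. Since $\omega_e$ has at least five possible values in $[-5\pi,5\pi]$, this has conditional probability at least some $p_0=p_0(\beta)>0$.

For every full $e$, replace $\omega_e$ by an independent sample from its law conditioned on $N_e$. The result $\omega^0$ has the law of a local lift. Given $(\theta,\omega^0)$, the edges of $\cE$ are full independently, each with probability at least $p_0$. The set $\cV(\omega)$ is obtained from $\cV(\omega^0)$ by adding the four dual edges around each full edge, and these quadruples partition the dual edges. Hence $\cV(\omega)$ dominates the union of $\cV(\omega^0)$ with an independent percolation of parameter $p_0/4$, and Theorem~\ref{thm:sprinkled} applies.
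\end{proof}

\begin{remark}
Lines that meet at a dual vertex count as connected. We do not prove that an infinite line remains after such meetings are resolved, and for the XY model we do not remove the sprinkling. We make no claim for $\beta\ge\beta_c$. In particular, we neither prove nor use the expected fact that long-range order sets in at $\beta_c$.
\end{remark}

\section{Coin flips and weak mixing}\label{sec:mixing}

In this section we show that boundary conditions are forgotten exponentially fast. For $\Delta\subset\IZ^3$, let $\Delta^r$ be the set of vertices within $\ell^\infty$ distance $r$ of $\Delta$. We ignore integer parts.

\begin{theorem}[Weak mixing]\label{thm:mixing}
For all $E$, $\ell\ge1$, $\Delta$ with $|\Delta|\le\ell^4$, and all $\xi,\xi'$, the laws of $\theta|_\Delta$ under $\mu^\xi_{\Delta^\ell,E}$ and $\mu^{\xi'}_{\Delta^\ell,E}$ are at total variation distance at most $Ce^{-c\ell}$.
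\end{theorem}

Write $\cos\theta_x=\sigma_x\cos\varphi_x$ and $\sin\theta_x=\tau_x\sin\varphi_x$, with signs $\sigma_x,\tau_x$ and \emph{amplitude} $\varphi_x\in[0,\pi/2]$. Given $\theta$, we colour the edges of $E$ independently. An edge may be red, blue, both or neither.
\begin{itemize}
\item In the XY model, $xy$ is red with probability $(1-e^{-2\beta\cos\theta_x\cos\theta_y})_+$, and independently blue with probability $(1-e^{-2\beta\sin\theta_x\sin\theta_y})_+$.
\item In the Villain model, run a Brownian bridge on the circle from $\theta_x$ to $\theta_y$ for time $1/\beta$. The edge is red if the cosine of the bridge never vanishes, and blue if its sine never vanishes.
\end{itemize}
In both cases an edge is uncoloured with probability at least $c_0>0$, whatever $\theta$ is. The joint weight of an edge is a function of $\varphi_x,\varphi_y$ and its colours, multiplied by $\mathbf 1_{\sigma_x=\sigma_y}$ if it is red and by $\mathbf 1_{\tau_x=\tau_y}$ if it is blue. For the Villain model this is the reflection principle. Let $X$ denote the amplitudes together with the colours. It follows that, given $X$, the sign $\sigma$ is constant on red clusters and $\tau$ is constant on blue clusters. On clusters that avoid the boundary, these signs are independent fair coins.

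Prescribe the amplitudes on the outer boundary of $\Lambda$ and two partitions of this boundary. Sum over all signs such that $\sigma$ is constant on the classes of the first partition and $\tau$ on those of the second. We call the resulting law of $X$, on $\Lambda$ and the edges touching it, \emph{unfrustrated}. Conditioning on $X$ outside a subset of $\Lambda$ gives an unfrustrated law in that subset. A constant boundary condition $\xi\equiv t$ also gives an unfrustrated law, and we write $X^t$ for a sample from it. Say that $X\preceq X'$ if $X'$ has smaller $\varphi$, more red edges and fewer blue edges. The monotonicity in the next lemma is essentially due to Chayes \cite{Cha}.

\begin{lemma}\label{lem:monotone}
If $X$ has an unfrustrated law in $\Lambda$, there is a coupling with $X^{\pi/2}\preceq X\preceq X^0$. If $\Lambda_n(x)\subset\Lambda$, then the probability that a path of one colour joins $x$ to the complement of $\Lambda_n(x)$ is at most $Ce^{-cn}$.
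\end{lemma}

\begin{proof}
Consider first an XY model with couplings $J_{xy}\ge0$ on any finite graph. Given $\varphi$, the signs form two independent ferromagnetic Ising models, with couplings $J_{xy}\cos\varphi_x\cos\varphi_y$ and $J_{xy}\sin\varphi_x\sin\varphi_y$. The colours are their random-cluster representations. The logarithmic derivative in $\varphi_x$ of the density of $\varphi$ is
\[
\sum_y J_{xy}\big(\cos\varphi_x\sin\varphi_y\langle\tau_x\tau_y\rangle_\varphi-\sin\varphi_x\cos\varphi_y\langle\sigma_x\sigma_y\rangle_\varphi\big).
\]
By the Griffiths inequalities, this increases with the other amplitudes (including those on the boundary) and with the wiring of $\tau$, and it decreases with the wiring of $\sigma$. Holley's criterion therefore orders the amplitudes. Given ordered amplitudes, the comparison inequalities for random-cluster measures order the colours. The wiring of $\tau$ is irrelevant when $\varphi=0$ on the boundary, so $X^0$ is the largest law. Likewise $X^{\pi/2}$ is the smallest.

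For the Villain model, replace each edge by $N$ XY edges in series with coupling $N\beta$, and give it a colour if all $N$ pieces have that colour. As $N\to\infty$, the normalized edge weight converges to the Villain weight (see \cite{AHPS}), and the angles along the edge converge to the Brownian bridge. A bridge that meets a zero of the cosine almost surely crosses it. If it stays away from these zeros, all pieces are red with probability $1-O(Ne^{-cN})$. The same holds for blue. So the laws of $X$ converge, and the ordering passes to the limit. The correlation inequalities used next pass to the limit as well.

Let $m_n$ be the mean of $\cos\theta_0$ in $\Lambda_n$ with $\xi\equiv0$ and all edges present. The Lieb--Rivasseau inequality \cite{Lieb,Riv} states that, in an XY ferromagnet, if $0$ lies in a subgraph $H$ whose boundary $\partial H$ separates it from $z$, then
\[
\langle\cos(\theta_0-\theta_z)\rangle\le\sum_{y\in\partial H}\langle\cos(\theta_0-\theta_y)\rangle_H\,\langle\cos(\theta_y-\theta_z)\rangle .
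\]
Ginibre's inequality \cite{Gin} states that these correlations increase with the couplings. Contracting the complement of $\Lambda_n$ to a point $z$, we obtain
\[
m_n\le m_{n-k}\sum_{y\in\partial\Lambda_k}\langle\cos(\theta_0-\theta_y)\rangle_{\Lambda_k}.
\]
Since $\beta<\beta_c$, the sum is less than $1$ for some $k$, and so $m_n\le Ce^{-cn}$.

Now let $\cA$ be the event that a red path joins $0$ to the boundary, under $\mu^0_{\Lambda_n,E}$. The coin flips and Ginibre's inequality give $\IE[\cos\varphi_0;\cA]=\IE[\cos\theta_0]\le m_n$. As $\theta_0$ has a bounded density, $\IP(\cA)\le m_n/a+Ca$ for all $a>0$, so $\IP(\cA)\le C\sqrt{m_n}$. The second claim follows by conditioning outside $\Lambda_n(x)$ and using the first claim, together with the symmetry between the colours.
\end{proof}

A general $\xi$ is not covered by the lemma, because it forbids connections between boundary vertices of opposite signs. We deal with this by a version of the minimal section argument (see \cite{BIV}).

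\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
We may assume that $\ell$ is large and $\xi'\equiv0$. Under $\mu^\xi_{\Delta^\ell,E}$, let $\cC$ be the set of vertices of $\Delta^\ell$ joined to its complement by a path of one colour. Let $F_r=\{\cC\cap\Delta^r=\emptyset\}$. This event is determined by the edges with an endpoint outside $\Delta^r$, and on $F_r$ so are all clusters of the boundary. Hence, given $F_r$ and $X$ outside a subset of $\Delta^{r-1}$, the law of $X$ in that subset is unfrustrated.

\emph{Step 1: $\IP(F_{\ell/2})\ge1-Ce^{-c\ell}$.} Tile $\IZ^3$ by blocks of side $K$. Call a block \emph{bad} if one of its vertices $x$ is joined to the complement of $\Lambda_K(x)$ by a path of one colour. Put $V_r=|\cC\cap\Delta^r|$ and fix $r\in[3\ell/4,\ell]$. Let
\[
A=\cC\cap(\Delta^r\setminus\Delta^{r-1}),\qquad N=V_r-V_{r-4K}\ge|A|,
\]
and let $S$ be the set of blocks meeting $\cC\cap\Delta^{r-4K}$. All blocks of $S$ are bad. Erasing the colours of the edges from $A$ to the complement of $\Delta^r$ produces $F_r$ and keeps these blocks bad. Among them are $|S|/64$ blocks whose $K$-neighbourhoods touch no common edge. So for any given values of $A$ and $S$, Lemma~\ref{lem:monotone} bounds the probability of these values by
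\[
c_0^{-6|A|}\,\big(CK^3e^{-cK}\big)^{|S|/64}.
\]

Each connected component of $S$ contains a neighbour of $\cC\cap(\Delta^r\setminus\Delta^{r-4K})$, so there are at most $6N$ components. Given $N$, there are at most $\ell^{CN}$ ways to choose $A$ and one block in each component, because $|\Delta^\ell|\le C\ell^7$. There are then at most $C_1^n$ ways to choose $S$ with $|S|=n$, where $C_1$ is an absolute constant. If we fix $K$ large, the probability of given values of $N$ and $n$ is therefore at most $\ell^{CN}e^{-2n}$.

We sum this bound over $r$, $N$ and $n$. Outside an event of probability $Ce^{-c\ell}$, for every $r$ as above, $|S|\ge\ell/(8K^3)$ implies $|S|\le CN\log\ell$. If $F_{\ell/2}$ fails, then $K^3|S|\ge V_{r-4K}\ge\ell/8$ for all these $r$, and thus
\[
V_{r-4K}\le C(V_r-V_{r-4K})\log\ell .
\]
This gives $V_\ell\ge(1+c/\log\ell)^{c\ell}$, which contradicts $V_\ell\le C\ell^7$.

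\emph{Step 2: comparison of unfrustrated laws.} Let $\Lambda=\Delta^{\ell/2-1}$ and $D=\Delta^{\ell/4}$. Under $\mu^{\pi/4}_{\Lambda,E}$, reverse the coins of all red clusters that avoid the boundary. This preserves the measure. By Lemma~\ref{lem:monotone}, with probability $1-Ce^{-c\ell}$ it acts on $D$ as $\theta\mapsto\pi-\theta$. So the boundary conditions $\pi/4$ and $3\pi/4$ give laws on $D$ within total variation distance $Ce^{-c\ell}$. By rotation, the same is true of the boundary conditions $0$ and $\pi/2$.

Take an unfrustrated $X$ in $\Lambda$, coupled so that $X^{\pi/2}\preceq X\preceq X^0$. Then $\IE|\varphi_x-\varphi^0_x|\le\IE\varphi^{\pi/2}_x-\IE\varphi^0_x\le Ce^{-c\ell}$ for $x\in D$. In the same way, $X$ and $X^0$ have the same colours in $D$ with probability $1-Ce^{-c\ell}$. With such a probability the clusters meeting $\Delta^1$ also stay in the interior of $D$, and we then give them the same coins.

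Together with Step 1, this couples $\theta\sim\mu^\xi_{\Delta^\ell,E}$ and $\theta^0\sim\mu^0_{\Lambda,E}$ so that
\[
\IE\sum_{x\in\Delta^1}|e^{i\theta_x}-e^{i\theta^0_x}|\le Ce^{-c\ell}.
\]
Since $\log w$ is smooth, the conditional law in $\Delta$ is Lipschitz, in total variation, as a function of the spins in $\Delta^1\setminus\Delta$. So the two laws on $\Delta$ are within $Ce^{-c\ell}$. The law of $\theta^0$ does not depend on $\xi$, which proves the theorem.
\end{proof}

\section{Linking numbers and long vortex clusters}\label{sec:linking}

From now on we fix a local lift, on which constants may depend, and write $\cV$ for its vortex set. In this section we show that $\cV$ has large clusters at every scale.

\begin{proposition}[Long clusters]\label{prop:long}
For all large $R$, with $\mu$-probability at least $1/5$, some cluster of $\cV$ of diameter greater than $R$ meets $\Lambda_{11R}$.
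\end{proposition}

\begin{proof}
The vorticity restricted to a finite cluster $Q$ is a finite integer cycle of the dual lattice. It can therefore be written as $dk_Q$, where $k_Q$ is an integer function on the oriented edges that cross the bounding box of $Q$. Choose $k_Q$ by a deterministic rule, and put
\[
\hat\omega=\omega-2\pi\sum_{Q:\ \operatorname{diam}Q\le R}k_Q .
\]
The sum of $\sum_Qk_Q$ along a closed curve is the total linking number of the small clusters with that curve. It is the analogue of the winding field of \cite{BCL}. The function $\hat\omega$ is again a lift of $\theta$, and its vorticity is carried by the clusters of diameter greater than $R$.

Colour the edges as in Section~\ref{sec:mixing}. Reverse the coins of all red and all blue clusters that have diameter at most $R$ and lie in $\{x_1>0\}$, and call the result $\theta'$. This is a local involution. It preserves the joint law of angles and colours in boxes with free boundary conditions, and hence under $\mu$. Define $\omega'$ and $\hat\omega'$ from $\theta'$ using the same labels. For large $R$, both $\hat\omega_e$ and $\hat\omega'_e$ are determined by the angles, colours and labels within distance $3R$ of $e$.

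Consider the square $[-10R,10R]^2\times\{0\}$. Let $H_\pm$ be the sum of $\hat\omega'-\hat\omega$ along its side $\{x_2=\pm10R\}$, in the direction of increasing $x_1$. By Lemma~\ref{lem:monotone}, with probability $1-o(1)$ all red and blue clusters meeting $\Lambda_{13R}$ have diameter at most $R$. On this event $\theta'=\theta$ within distance $3R$ of the left side, and $\theta'=\theta+\pi$ within distance $3R$ of the right side. It follows that $H_\pm\in\pi+2\pi\IZ$, so $H_\pm\ne0$. Since the lift depends only on differences of angles, it also follows that $\hat\omega'=\hat\omega$ on the left and right sides.

The involution changes the sign of $H_\pm$, so each of these variables has a symmetric law. By Theorem~\ref{thm:mixing} with $\ell=R$, they are independent up to an error $o(1)$. Thus $H_+H_-<0$ with probability $1/2-o(1)$. When both events occur, $\hat\omega$ and $\hat\omega'$ have different circulations around the square. By Stokes' formula, one of them then has nonzero vorticity on a plaquette of the square. They have the same law, so for $\hat\omega$ this has probability at least $1/4-o(1)$.
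\end{proof}

\section{Sampling from independent variables}\label{sec:sampling}

Let $\mu_\IT$ be the model on the torus $\IT=(\IZ/2L\IZ)^3$, with $L$ large. We sample it by starting from independent angles and switching on the interactions in random order, making a local correction each time. Local resampling of a similar kind is used in perfect simulation \cite{FGY}. What matters for us is that large corrections are unlikely even after conditioning on the final configuration.

\begin{proposition}[Sampling by local updates]\label{prop:sampling}
There are $R_*$ and $\kappa>0$, independent of $L$, and an algorithm of the following form.
\begin{itemize}
\item[(1)] Give each $v\in\IT$ an independent uniform angle $\alpha_v$ and an independent uniform time $t_v\in(0,1)$.
\item[(2)] Give each \emph{update} $(v,R)$, $R_*\le R\le L$, an independent variable $Y_{v,R}$. It consists of a uniform variable and a bit that declares the update \emph{active} with probability $\eps_R$, where $\eps_{R_*}=1$ and $\eps_R=e^{-\kappa R}$ for $R>R_*$.
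\item[(3)] Starting from $\alpha$, apply the active updates in order of increasing $t_v$, and for each $v$ in order of increasing $R$. The update $(v,R)$ changes the angles in $\Lambda_R(v)$ as a function of $Y_{v,R}$ and of the current angles and the times in $\Lambda_{R+1}(v)$.
\end{itemize}
The output $\theta$ has law $\mu_\IT$. For every set $\Gamma$ of updates and every event $\cA$,
\begin{equation}\label{eq:decouple}
\IP\big(\text{all of $\Gamma$ is active},\ \theta\in\cA\ \big|\ (t_v)\big)\le\mu_\IT(\cA)\prod_{(v,R)\in\Gamma}3\eps_R .
\end{equation}
\end{proposition}

\begin{proof}
Condition on the times. Let $w_v(\theta)$ be the product of the weights of the three edges leaving $v$ in the positive directions. Fix $v$, and let $\nu$ be the probability measure with density proportional to $\prod_{t_u<t_v}w_u$. Let $g_R$ be the conditional expectation of $w_v$ under $\nu$ given the angles outside $\Lambda_R(v)$, and put $\nu_R=(w_v/g_R)\,\nu$. This is a probability measure with the same marginal as $\nu$ outside $\Lambda_R(v)$. As $\Lambda_L(v)=\IT$, the measure $\nu_L$ has density proportional to $\prod_{t_u\le t_v}w_u$.

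The update $(v,R_*)$ resamples $\Lambda_{R_*}(v)$ from the conditional law of $\nu_{R_*}$. It takes $\nu$ to $\nu_{R_*}$.

Let $R>R_*$. The function $g_R$ is an average of values of $g_{R-1}$, whose oscillation is at most $Ce^{-cR}$ by Theorem~\ref{thm:mixing}. Hence, for suitable $R_*$ and $\kappa$,
\[
\Big|\frac{d\nu_R}{d\nu_{R-1}}-1\Big|=\Big|\frac{g_{R-1}}{g_R}-1\Big|\le\frac{\eps_R}2 .
\]
So $\nu_R=(1-\eps_R)\nu_{R-1}+\eps_R\lambda_R$ for a probability measure $\lambda_R\le\frac32\nu_{R-1}\le3\nu_R$. These three measures have the same marginal outside $\Lambda_R(v)$. The conditional law of $\lambda_R$ in $\Lambda_R(v)$ depends only on the angles and times in $\Lambda_{R+1}(v)$. When active, the update $(v,R)$ resamples from this conditional law. Averaged over its bit, it takes $\nu_{R-1}$ to $\nu_R$. This proves that the output has law $\mu_\IT$.

For \eqref{eq:decouple}, follow the law of the current angles restricted to the event that all updates of $\Gamma$ met so far were active. Suppose that before some update it is at most $a$ times the unrestricted law. An update outside $\Gamma$ preserves this bound. After an update $(v,R)\in\Gamma$ with $R>R_*$, the restricted law is at most $a\eps_R\lambda_R\le3a\eps_R\nu_R$. The case $R=R_*$ is trivial.
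\end{proof}

\section{Infinite vortex clusters}\label{sec:infinite}

In this section we prove Theorem~\ref{thm:sprinkled}. Fix $s_0>0$ and let $s\in[s_0,1)$. Constants may depend on $s_0$, but not on $s$, on the large number $L$, or on $o$ and $n$ below.

On the dual of $\IT$, let $G$ be the union of $\cV$ with an independent Bernoulli percolation of parameter $s$. Fix a dual vertex $o$ and $2\le n<L$. Let $\cC_1$ be the cluster of $o$, and let $\cC_2$ be the set of vertices connected to $\partial\Lambda_n(o)$. Define
\begin{gather*}
p=\IP(\cC_1\cap\cC_2\neq\emptyset),\qquad T(x,y)=\IP(x\in\cC_1,\ y\in\cC_2,\ \cC_1\cap\cC_2=\emptyset),\\
q(r)=\sum_{|x-y|\le r}T(x,y).
\end{gather*}
Call an edge \emph{pivotal} if $\cC_1$ and $\cC_2$ are disjoint and the edge joins them. Then $q(1)$ is the mean number of pivotal edges, and Russo's formula gives $dp/ds\ge q(1)$. Finally, mark each dual vertex independently with probability $1/n$. Let $M$ be the maximum over $x$ of the probability that the cluster of $x$ contains a mark.

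We need two estimates, whose proofs follow that of the theorem.

\begin{proposition}\label{prop:osss}
We have $p\,(\frac12-M)\le C\sqrt M\sum_{r\ge1}e^{-cr}q(r)$.
\end{proposition}

\begin{proposition}\label{prop:bridge}
For every $\eta>0$ there is $C_\eta$ such that $q(r)\le C_\eta e^{\eta r}q(1)$ for all $r$ and all large $L$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sprinkled}]
The propositions give $\frac d{ds}\log p\ge c/\sqrt M$ whenever $M\le1/4$. Note that $M$ increases with $s$. Let $p_k(s)$ be the maximum over $x$ of the probability, on the infinite lattice, that $x$ is connected to $\partial\Lambda_k(x)$ in $G$. By Theorem~\ref{thm:mixing}, probabilities of local events converge as $L\to\infty$, so $\limsup_LM\le p_k(s)+(2k+1)^3/n$. Integrating, we find for $s_0\le s<s'<1$ that
\begin{equation}\label{eq:step}
p_k(s')+\frac{(2k+1)^3}n<b\le\frac14\quad\Longrightarrow\quad p_n(s)\le\exp\Big(-\frac{c(s'-s)}{\sqrt b}\Big).
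\end{equation}

Suppose that $p_k(2s_0)\to0$ for some $s_0<1/2$. Take $a_0>0$ small, choose $k_0$ with $p_{k_0}(2s_0)\le a_0$, and put $u_0=2s_0$. Define
\[
a_{j+1}=a_j^4,\qquad k_{j+1}=\big\lceil(2k_j+1)^3/a_j\big\rceil,\qquad u_{j+1}=u_j-a_j^{1/4}.
\]
If $a_0$ is small enough, then $u_j\ge s_0$ for all $j$, and \eqref{eq:step} with $b=3a_j$ gives by induction
\[
p_{k_{j+1}}(u_{j+1})\le\exp\big(-ca_j^{-1/4}\big)\le a_{j+1}.
\]
Another induction gives $k_j\le a_j^{-D}$ for some constant $D$. So $p_{k_j}(s_0)$ decays faster than any power of $k_j$. But Proposition~\ref{prop:long} and a union bound give $p_k(s_0)\ge ck^{-3}$, a contradiction.

Hence there is an infinite cluster with positive probability for every $s>0$. The unique Gibbs measure $\mu$ is tail trivial, so $G$ is ergodic under $2\IZ^3$, and this probability is $1$.
\end{proof}

For Proposition~\ref{prop:osss} we use the two-function inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}. Let $f,g$ be $\{0,1\}$-valued functions of finitely many independent variables. Suppose that an algorithm determines $f$ and reads the variable $W$ with probability $\delta(W)$. Let $I(W)$ be the probability that resampling $W$ changes $g$. Then
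\begin{equation}\label{eq:osss}
|\operatorname{Cov}(f,g)|\le\sum_W\delta(W)I(W).
\end{equation}
Its use for sharp thresholds is due to Duminil-Copin, Raoufi and Tassion \cite{DRT}, and the exploration from random marks to Hutchcroft \cite{Hut}.

\begin{proof}[Proof of Proposition~\ref{prop:osss}]
Sample $\theta$ by Proposition~\ref{prop:sampling}. Let $Z_v$ consist of $\alpha_v$, $t_v$, the label $U_v$, and the Bernoulli variables of three dual edges next to $v$. Then $G$ is a function of the independent variables $Z_v$ and $Y_{v,R}$. Let $g$ be the indicator that $\cC_1$ meets $\cC_2$, and $f$ the indicator that $\cC_1$ contains a mark. If $g=1$, then $|\cC_1|\ge n$, so
\[
\operatorname{Cov}(f,g)\ge p\big(1-(1-1/n)^n-M\big)\ge p\big(\tfrac12-M\big).
\]
We apply \eqref{eq:osss} given the marks, of which $g$ is independent, and then average.

\emph{Chains.} A \emph{chain} from a box $B_0=\Lambda_\rho(v)$ is a sequence of $k\ge0$ updates $(v_i,R_i)$ with distinct centres, such that each box $B_i=\Lambda_{R_i+1}(v_i)$ meets $B_{i-1}$. Its \emph{reach} is $h=\rho+\sum_i2(R_i+1)$, and all its boxes lie in $\Lambda_h(v)$. Given $B_{i-1}$ and $R_i$, there are at most $CR_i^3|B_{i-1}|$ choices of $v_i$. Therefore
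\begin{equation}\label{eq:chains}
\sum_{\text{chains}}\frac{k+1}{k!}\,e^{\kappa h/8}\prod_{i=1}^k3\eps_{R_i}\le\rho^3e^{\kappa\rho/8}\sum_{k\ge0}\frac{(k+1)C^k}{k!}\le C\rho^3e^{\kappa\rho/8}.
\end{equation}

\emph{Revealments.} The algorithm explores the clusters of all marks. To find the edges of $G$ at $x$, it examines a box of fixed size around $x$ at time $1$. To \emph{examine} a box $B$ at time $t$ means the following. Read $Z_u$ for $u\in B$, and all $Y_{v,R}$ with $\Lambda_{R+1}(v)\cap B\ne\emptyset$. If such an update $(v,R)$ is active, read $Z_v$. If moreover $t_v<t$, examine at time $t_v$ the box $\Lambda_{R'+1}(v)$, where $R'$ is the largest active radius at $v$. By induction, this determines the angles in $B$ just before time $t$.

Let $r(x)$ be the largest distance from $x$ to a vertex $u$ such that this procedure reads $Z_u$. Every such $u$ lies in a box of an active chain whose times decrease, except possibly at the last step. By \eqref{eq:chains}, $r(x)$ has an exponential tail. The procedure is run only from vertices $x$ connected to a mark, so the Cauchy--Schwarz inequality gives
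\begin{equation}\label{eq:reveal}
\delta(Z_u)\le\sum_x\sqrt{M\,\IP(r(x)\ge|x-u|)}\le C\sqrt M,\qquad\delta(Y_{v,R})\le CR^3\sqrt M .
\end{equation}
The second bound holds because $Y_{v,R}$ is read only if $Z_u$ is read for some $u\in\Lambda_{R+1}(v)$.

\emph{Influences.} Resample $Z_v$ or one $Y_{v,R}$, and call the new graph $G'$. Let $R'$ be the largest radius that is active at $v$ in either run. If $Y_{v,R}$ was resampled, then $G'=G$ unless $R'\ge R$.

Declare $B_0=\Lambda_{R'+1}(v)$ infected. Go through the active updates with other centres in order, and infect the box of an update if it meets the infected set. The two runs always agree outside the infected set. Hence $G$ and $G'$ agree outside $\Lambda_{h+C}(v)$, where $h$ is the largest reach of an active chain from $B_0$ that has increasing times and does not use the centre $v$.

If $g=0$ for $G$ and $g=1$ for $G'$, then $G$ satisfies the event
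\[
\mathcal P(v,h)=\{\cC_1\text{ and }\cC_2\text{ are disjoint and both meet }\Lambda_{h+C}(v)\}.
\]
The times of a given chain increase with probability $1/k!$. The labels and the Bernoulli variables are independent of the updates, so \eqref{eq:decouple} applies to $\mathcal P(v,h)$. The update $(v,R')$ is active in the first run or in the independent resampling, which contributes a further factor of at most $4\eps_{R'}$. A union bound and the symmetry between the two runs give
\[
I(Z_v)+\sum_RR^3I(Y_{v,R})\le C\sum_{R'}(R')^4\eps_{R'}\sum_{\text{chains}}\frac{\IP(\mathcal P(v,h))}{k!}\prod_{i=1}^k3\eps_{R_i}.
\]
By \eqref{eq:chains}, this is at most $C\sum_he^{-\kappa h/8}\IP(\mathcal P(v,h))$. Finally, $\sum_v\IP(\mathcal P(v,h))\le Ch^3q(Ch)$. Inserting these bounds and \eqref{eq:reveal} into \eqref{eq:osss} completes the proof.
\end{proof}

Opening a path between $\cC_1$ and $\cC_2$, as in the method of Aizenman and Grimmett \cite{AG}, would only give $q(r)\le e^{Cr}q(1)$. To reduce the exponent we cover most of the distance with the vortex clusters of Proposition~\ref{prop:long}. This is in the spirit of the bridging arguments of \cite{DGRS}.

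\begin{proof}[Proof of Proposition~\ref{prop:bridge}]
Let $\mathcal T(x,y)$ be the event in the definition of $T(x,y)$, and let $\gamma$ be a path of $j$ edges from $x$ to a vertex $a$. Then for every vertex $b$,
\begin{equation}\label{eq:open}
\IP\big(\mathcal T(x,y),\ a\leftrightarrow b\big)\le s_0^{-j}\Big(T(b,y)+\sum_{e\in\gamma}\IP(e\text{ is pivotal})\Big).
\end{equation}
Indeed, set the Bernoulli variables of $\gamma$ to $1$, one at a time. Either some edge is pivotal when its turn comes, or $\mathcal T(b,y)$ holds at the end. Taking $a=b=y$ shows that $q(r)\le C(r)q(1)$ for each fixed $r$.

Let $K$ be a large integer and $\ell=K^{4/5}$. In what follows, $C$ and $c$ do not depend on $K$. Fix $x,y$ with $|x-y|>K^2$, and let $u$ be the unit vector along a shortest segment from $x$ to $y$.

\emph{A vortex path in direction $u$.} By Proposition~\ref{prop:long} with $R=2K$, with $\mu$-probability at least $1/5$ the set $\cV$ contains a path in $\Lambda_{CK}$ of Euclidean diameter at most $3K$ whose endpoints are at distance at least $K$. Any vector $z$ can be mapped by sign changes and a cyclic permutation to a vector $z'$ with $z'\cdot u\ge|z|/3$. So with probability at least $c$ there is such a path whose extent in direction $u$ is at least $K/3$.

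Apply the pigeonhole principle to the lowest and highest points of this path in direction $u$, and translate by an element of $2\IZ^3$. We obtain deterministic vertices $a,b$ with
\[
|a-x-5\ell u|\le2,\qquad(b-a)\cdot u\ge K/3,
\]
such that, with $\mu$-probability at least $cK^{-6}$, they are connected by $\cV$ inside the half-ball
\[
H=\{z:\ |z-a|\le3K,\ (z-a)\cdot u\ge0\}.
\]

Let $B$ be the set of dual vertices within Euclidean distance $3\ell$ of $H$. Every $z\in B$ satisfies $|z-x|\le4K$ and $(z-x)\cdot u\ge2\ell-2$. Since $|z-y|\le|x-y|-(z-x)\cdot u+|z-x|^2/(2|x-y|)$, we get
\begin{equation}\label{eq:closer}
|z-y|\le|x-y|-\ell\quad\text{for }z\in B,\qquad|b-y|\le|x-y|-K/3 .
\end{equation}

\emph{Using the path.} Let $\mathcal T'$ be the event that $\mathcal T(x,y)$ holds and $\cC_1\cup\cC_2$ avoids $B$. It is determined by the edges of $G$ with an endpoint outside $B$. The vortex edges in $H$ are determined by the angles and labels in a bounded neighbourhood $\Delta$ of $H$. For large $K$ we have $|\Delta|\le\ell^4$, and $\mathcal T'$ does not depend on the angles and labels in $\Delta^\ell$. Theorem~\ref{thm:mixing} therefore gives
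\[
\IP(\mathcal T',\ a\leftrightarrow b)\ge\big(cK^{-6}-Ce^{-c\ell}\big)\IP(\mathcal T')\ge\tfrac12cK^{-6}\,\IP(\mathcal T').
\]
If $\mathcal T(x,y)$ holds and $\mathcal T'$ fails, then $B$ meets $\cC_1$ or $\cC_2$. Using \eqref{eq:open} with a path $\gamma$ of at most $C\ell$ edges from $x$ to $a$, we conclude that
\[
T(x,y)\le\sum_{z\in B}\big(T(z,y)+T(x,z)\big)+CK^6s_0^{-C\ell}\Big(T(b,y)+\sum_{e\in\gamma}\IP(e\text{ is pivotal})\Big).
\]

\emph{The recursion.} We sum over the pairs with $K^2<|x-y|\le r$ and use \eqref{eq:closer}. A given $z$, $b$ or $e$ arises from at most $CK^3$ vertices $x$, and each $x$ has at most $Cr^3$ partners $y$. Since $q(4K)\le q(K^2)\le C(K)q(1)$, we obtain
\[
q(r)\le CK^3q(r-\ell)+CK^9s_0^{-C\ell}q(r-K/3)+C(K)\,r^3q(1).
\]
As $\log K\ll\ell\ll K$, we can fix $K$ so large that
\[
CK^3e^{-\eta\ell}+CK^9s_0^{-C\ell}e^{-\eta K/3}\le\tfrac12 .
\]
The bound $q(r)\le C_\eta e^{\eta r}q(1)$ now follows by induction on $\lceil r\rceil$.
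\end{proof}

\end{document}
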